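\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\spc}{sp}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
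\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\hG}{\widehat G}\newcommand{\hH}{\widehat H}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\scn}{\mathrm{sc}}
\newcommand{\der}{\mathrm{der}}\newcommand{\sss}{\mathrm{ss}}

\begin{document}
\title[Characterizing the local Langlands correspondence]{Characterizing the local Langlands correspondence in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $p$, the local Langlands correspondence for quasi-split $p$-adic groups is determined by stability, cyclic base change and the Deligne--Kazhdan correspondence. We also show that the usual local conditions, including all twisted endoscopic character identities, determine it if and only if $p$ is odd. For $p=2$ they fail to do so even when $r\circ\phi$ is prescribed for every representation $r$ of the $L$-group.
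\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The reciprocity map of local class field theory is singled out by a short list of properties. By a theorem of Henniart \cite{Hen93}, so is the local Langlands correspondence (LLC) for $\GL_n$. Gan and Takeda \cite{GT11} gave such a list for $\GSp_4$. Ganapathy \cite{Gan15} carried their correspondence to local function fields, and used its uniqueness to see that the result does not depend on the auxiliary $p$-adic field.

For a general group, finding a characterization is Question 2.1 of Kaletha's address \cite{Kal22} and a main theme of Harris's survey \cite{Har22}. The lists above rely on $\gamma$-factors, and none is known on the analytic side for $E_8$. The expected properties that we consider are of three kinds.
\begin{enumerate}[(a)]
\item The LLC is compatible with class field theory, central isogenies, restriction of scalars and parabolic induction. It preserves Langlands--Shahidi $\gamma$-factors where they are defined.
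\item Each tempered packet carries a stable character. These characters satisfy the identities of twisted endoscopy, which include cyclic base change.
\item If $F$ is close to a local function field $F'$, the transfers of Deligne and Kazhdan carry the LLC over $F$ to the LLC over $F'$. This is Diagram (1.1) of \cite{Gan15}.
\end{enumerate}
In Section \ref{axioms} we state (a) and (b) as conditions (L1)--(L6), and (c) as condition (DK). A \emph{correspondence} is a family of maps from tempered representations onto bounded parameters, one for each quasi-split group over each finite extension of $\Q_p$.

\begin{theorem}\label{main}
\begin{enumerate}[(1)]
\item For every $p$, at most one correspondence satisfies stability, the cyclic base change identities and {\rm(DK)}.
\item If $p$ is odd, at most one correspondence satisfies {\rm(L1)--(L6)}. If $p=2$, any two such correspondences agree on $I_F\times\SL_2(\C)$.
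\item Let $p=2$ and let $\cL$ satisfy {\rm(L1)--(L6)}. Then there is $\cL'\neq\cL$ that also satisfies {\rm(L1)--(L6)}, and for which $r\circ\cL'(\pi)\cong r\circ\cL(\pi)$ for every $G$, every tempered $\pi$ and every representation $r$ of ${}^LG$. The two differ for $\GSp_{16}(\Q_2)$.
\end{enumerate}
\end{theorem}

The theorem concerns uniqueness only. We do not prove that a correspondence with these properties exists. Part (3) shows that, for $p=2$, no future theory of $L$- and $\epsilon$-factors can complete the list (L1)--(L6), and that the Scholze--Shin equations cannot do so either. Part (1) shows that the diagram of \cite{Gan15} does complete it.

The closest earlier results are the following. Bertoloni Meli and Youcis \cite{BMY} characterize the supercuspidal part of the LLC by the Scholze--Shin equations, for groups whose parameters are determined by their compositions with representations. The idea of first identifying the packets by stability and then inducting over endoscopic groups is taken from their work. Cotner and Feng \cite{CF26} characterize the restriction to inertia of the parameters of Yu's supercuspidals. Induction along a solvable Galois image goes back to the proofs for $\GL_n$; see \cite{Har22, BPHT} for other groups. Ambiguities up to a character twist appear in \cite{BH99} for $\GL_n$ and in \cite{Xu18} for $\GSp_{2n}$. Homomorphisms into spin groups that are conjugate element by element, but not conjugate, were studied by Larsen \cite{Lar94}.

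We now describe the proof. Two correspondences differ by a permutation $\Psi$ of the parameters. In Section \ref{compare} we examine a minimal parameter that $\Psi$ moves. We find that $\Psi$ multiplies it by an unramified central cocycle of order $p$, and that its image has a very restricted shape. For odd $p$ this leaves one case outside type $A$, namely $E_6$ with $p=3$. It is treated in Section \ref{Esix}. There the $\gamma$-factors of the $27$-dimensional representation over $F$ need not detect the twist. We pass to a close field of characteristic $3$ and construct a tower of wild cyclic extensions over which they do. In Section \ref{two} we construct, for $p=2$, a nontrivial $\Psi$ that commutes with every twisted endoscopic embedding. The proof of Theorem \ref{main} is completed in Section \ref{final}.

\section{The expected properties}\label{axioms}

\subsection{Notation}
Except in Section \ref{Esix}, $F$ is a finite extension of $\Q_p$ in a fixed algebraic closure, with residue field of order $q$. We write $W_F\supset I_F\supset I_F^m$ for the Weil group, the inertia group and its upper numbering filtration. Put $L_F=W_F\times\SL_2(\C)$.

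Let $G$ be a quasi-split connected reductive group over $F$, with ${}^LG=\hG\rtimes W_F$. Let $\Pi(G)$ be the set of classes of irreducible tempered representations of $G(F)$. Let $\Phi(G)$ be the set of $\hG$-classes of parameters $\phi:L_F\to{}^LG$ that are bounded on $W_F$. We write $\phi_E$ for the restriction of $\phi$ to $L_E$, and
\[\bar\phi:L_F\longrightarrow\Aut(\hG_\ad)\]
for the action by conjugation. The semisimplification of $\phi$ is
\[\phi^\sss(w)=\phi\big(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\big).\]
It determines $\phi\in\Phi(G)$. Indeed, the polar decomposition recovers $\phi|_{W_F}$ and the cocharacter, and the cocharacter determines the $\SL_2$ in the centralizer of $\phi(W_F)$ up to conjugacy.

A $z$-extension is a central extension by an induced torus whose derived group is simply connected. We use freely that parameters lift through central torus extensions of the dual group \cite{Lab85}. A lift of a bounded parameter can be made bounded by an unramified twist.

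\subsection{The local conditions}
A \emph{correspondence} $\cL$ is a family of surjections $\Pi(G)\to\Phi(G)$ with finite fibers $\Pi_\phi$, for all $F$ and $G$. We require it to be compatible with products and, through Shapiro's lemma, with restriction of scalars. The following conditions are consequences of the standard conjectures; see \cite{Har22, Kal22, Tai25}.

\begin{enumerate}[(L1)]
\item For tori, $\cL$ is given by class field theory.
\item Let $f:G'\to G$ induce an isomorphism of adjoint groups. Then the constituents of $\pi\circ f$ have parameter ${}^Lf\circ\cL(\pi)$.
\item (\emph{Stability}) For each $\phi$ there is a stable distribution $\Theta_\phi=\sum_{\pi\in\Pi_\phi}n_\pi\Theta_\pi$ with all $n_\pi\ne0$. The $\Theta_\phi$ span the space of stable linear combinations of tempered characters.
\item (\emph{Twisted endoscopy}) Let $\theta$ be an automorphism of $G$ of finite order that preserves an $F$-pinning, and let $\omega$ be a unitary character of $G(F)$ coming from $H^1(W_F,Z(\hG))$. Let $(H,\cH,s,\xi)$ be an endoscopic datum for $(G,\theta,\omega)$, not necessarily elliptic, with a $z$-pair $(H_1,\xi_1)$ \cite[\S2]{KS99}. Suppose that $\varphi:L_F\to\cH$ gives bounded parameters $\phi_1=\xi_1\varphi$ and $\phi=\xi\varphi$. Then the transfer of $\Theta_{\phi_1}$ is a nonzero linear combination of twisted characters of members of $\Pi_\phi$.
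\item Suppose that $\pi$ is a subquotient of the representation induced from $\sigma\otimes\nu$, where $\sigma$ is a unitary supercuspidal representation of a Levi subgroup and $\nu$ is unramified. Then $\cL(\pi)^\sss$ is the image of $\nu\cdot\cL(\sigma)^\sss$. If $\phi$ is nontrivial on $\SL_2(\C)$, then $\Pi_\phi$ has a member that is not supercuspidal.
\item For $\GL_n$, $\cL$ is the usual correspondence. Each $\Pi_\phi$ has a generic member, and the Langlands--Shahidi $\gamma$-factors \cite{Sha90} of its generic members are the Artin $\gamma$-factors of $\phi$.
\end{enumerate}

The transfer in (L4) exists by \cite{Wal08, Ngo10}. We use only that it is a linear map independent of $\cL$, and that twisted characters are linearly independent.

Let $E/F$ be cyclic. Then $G$ is an endoscopic group of $\Res_{E/F}G_E$, twisted by a generator of $\Gal(E/F)$, and the map on parameters is $\phi\mapsto\phi_E$. We call this case of (L4) the \emph{cyclic base change identities}.

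\subsection{The Deligne--Kazhdan correspondence}\label{DKsec}
Local fields $F$ and $F'$ are $l$-close if their rings of integers are isomorphic modulo the $l$-th powers of the maximal ideals. Thus $F$ is $l$-close to $\F_q((t))$ when $e(F/\Q_p)\ge l$. Deligne \cite{Del84} then gives an isomorphism $W_F/I_F^l\cong W_{F'}/I_{F'}^l$ that preserves the ramification filtrations. Representations of bounded depth transfer between sufficiently close fields by the Kazhdan isomorphism \cite{Kaz86, Gan15, Gan22}. Over $F'=\F_q((t))$, every irreducible representation has a semisimple parameter, constructed by Genestier and Lafforgue \cite{GL17}. We fix an isomorphism of its coefficient field with $\C$.

\begin{enumerate}
\item[(DK)] Given $q$, a root datum and $m\geq1$, there is $l\ge m$ with the following property. Let $F$ be $l$-close to $\F_q((t))$ and let $G$ have the given root datum. Suppose that $I_F^m$ acts trivially on $\hG$ and that $\phi\in\Phi(G)$ is trivial on $I_F^m$. Then every member of $\Pi_\phi$ has a Kazhdan transfer, whose Genestier--Lafforgue parameter is the Deligne transfer of $\phi^\sss$.
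\end{enumerate}

\begin{remark}\label{tower}
Let $F_k$ be the layers of a totally ramified $\Z_p$-extension of $F$. The image of $I_F^m$ in $\Z_p$ is open, so the value $\psi_{F_k/F}(m)$ of the Herbrand function is eventually constant. Hence a parameter has bounded depth over all the $F_k$, while $e(F_k/\Q_p)\to\infty$.
\end{remark}

\section{Comparing two correspondences}\label{compare}

\subsection{The permutation $\Psi$}
Let $\cL$ and $\cL'$ be correspondences that satisfy (L3) and the cyclic base change identities. Objects attached to $\cL'$ carry a prime.

\begin{lemma}\label{Psi}
There are permutations $\Psi$ of the sets $\Phi(G)$ such that $\Pi'_\phi=\Pi_{\Psi\phi}$ and $\Theta'_\phi\in\C^\times\Theta_{\Psi\phi}$. If $E/F$ is a tower of cyclic extensions, then $\Psi(\phi_E)=(\Psi\phi)_E$.
\end{lemma}
\begin{proof}
The distribution $\Theta'_\phi$ is a linear combination of the $\Theta_{\phi_0}$, and these involve disjoint sets of characters. So each packet of $\cL'$ is a union of packets of $\cL$. The converse holds by symmetry, which gives the first claim. For $E/F$ cyclic, the transfer of $\Theta'_\phi$ is nonzero. It is supported both on $\Pi'_{\phi_E}=\Pi_{\Psi(\phi_E)}$ and on $\Pi_{(\Psi\phi)_E}$, so these packets are equal.
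\end{proof}

We call $\phi$ \emph{rigid} if $\Psi\phi=\phi$. For the rest of this section, $\cL$ and $\cL'$ satisfy (L1)--(L5).

\begin{lemma}\label{formal}
\begin{enumerate}[(a)]
\item $\Psi$ commutes with twisting by bounded classes in $H^1(W_F,Z(\hG)^0)$. The parameters $\phi$ and $\Psi\phi$ have the same image in $\Phi(Z(G)^0)$.
\item In the setting of {\rm(L4)}, if $\phi_1$ is rigid then so is $\phi$.
\item Let $G^\flat$ be a $z$-extension of $G_\ad$. Let $\phi\in\Phi(G)$ and $\phi^\flat\in\Phi(G^\flat)$ have the same projection to $\hG_\ad\rtimes W_F$. If $\phi^\flat$ is rigid then so is $\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (L1) and (L2), $\Psi$ is trivial for tori and commutes with the maps ${}^Lf$. Part (a) follows on applying this to $G\to G\times(G/G_\der)$ and to $Z(G)^0\times G_\scn\to G$. In (b), the distributions $\Theta_{\phi_1}$ and $\Theta'_{\phi_1}$ are proportional, so $\Pi_\phi$ meets $\Pi'_\phi$.

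For (c), put $G''=G\times_{G_\ad}G^\flat$. This is a $z$-extension of $G$, with kernel $D=Z(G^\flat)$, so $Z(\hG'')$ is connected. The images of $\phi$ and $\phi^\flat$ in $\Phi(G'')$ differ by a central twist. Hence the image of $\phi$ is rigid, and it suffices to see that $\Phi(G)\to\Phi(G'')$ is injective. If $g\in\hG''$ conjugates one parameter of $G$ to another, its image in $\widehat D$ is fixed by $W_F$. The group $\widehat D^{W_F}$ is connected, so this image lifts to $Z(\hG'')^{W_F}$. We may therefore take $g\in\hG$.
\end{proof}

\subsection{A minimal parameter that is not rigid}
A finite nilpotent group of automorphisms of a complex connected reductive group stabilizes a maximal torus \cite{BM55}. We need two consequences.

\begin{lemma}\label{fixed}
Let a finite solvable group $A$ act on a complex connected reductive group $R\ne1$, and let $\ell$ be a prime.
\begin{enumerate}[(a)]
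\item If $A$ is an $\ell$-group, it fixes an element of order $\ell$.
\item If $\ell\nmid|A|$ and $A$ fixes a central element $z$ of order $\ell$, then $z\in(R^A)^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $A$ act on the $\ell$-torsion of a stable maximal torus. For (b), induction along a subnormal series reduces us to $A=\langle\alpha\rangle$ of prime order $d\ne\ell$. Let $T$ be a stable maximal torus. Then $z^d$ lies in the image of $t\mapsto t\,\alpha(t)\cdots\alpha^{d-1}(t)$, which is a connected subgroup of $T^A$.
\end{proof}

Given $\phi$, let $\Gamma\supset\Gamma_I\supset P$ be the images under $\bar\phi$ of $W_F$, $I_F$ and wild inertia. The group $C=\Gamma_I/P$ is cyclic. We call $\phi$ \emph{good} if every prime dividing $|C|$ divides $q-1$.

\begin{proposition}\label{minimal}
Every good parameter is rigid. If some parameter is not rigid, then there are a field $F$ and an absolutely simple adjoint group over $F$, each of whose $z$-extensions $G$ has a parameter $\phi$ with the following properties.
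\begin{enumerate}[(a)]
\item $\phi$ is not rigid and is trivial on $\SL_2(\C)$.
\item $\Gamma$ is finite, $Z(\Gamma)=1$, $\Gamma^{\rm ab}$ is a $p$-group, and $P\neq1$.
\item The order of $Z=Z(\hG_\der)$ is divisible by $p$.
\item $\Psi\phi=a\phi$, where $a$ is a cocycle with values in $Z$ inflated from the unramified extension of degree $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
We argue either with all parameters or with good parameters only. The second is legitimate because each auxiliary parameter below is defined over an extension of $F$, and its group $\Gamma_I$ is a subquotient of that of $\phi$. Choose $\phi$ not rigid, with $\dim G_\ad$ minimal.

STEP 1: By (L1), $G_\ad\neq1$. By Lemma \ref{formal}(c) we may replace $G$ by any $z$-extension of $G_\ad$ without changing $\bar\phi$. Compatibility with products and restriction of scalars then shows that $G_\ad$ is absolutely simple.

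Suppose that $\phi$ is nontrivial on $\SL_2(\C)$. By (L5), some member of $\Pi'_\phi=\Pi_{\Psi\phi}$ has its cuspidal support on a proper Levi subgroup. By minimality, $\cL$ and $\cL'$ give this support the same parameter. So $\phi^\sss=(\Psi\phi)^\sss$ and $\phi$ is rigid. This contradiction proves (a).

STEP 2: We show that the centralizer of $\Gamma$ in $\Aut(\hG_\ad)$ is trivial. It is reductive, so otherwise it contains an element $\Ad(s)\hat\theta\neq1$ of finite order, with $\hat\theta$ pinned. Then $\hat\theta$ commutes with the Galois action. Take $G=(G_\scn\times T_\scn)/Z(G_\scn)$, where $T_\scn$ is the torus of the pinning. This is a $z$-extension to which the dual automorphism $\theta$ lifts.

The automorphism $\Ad(s)\hat\theta$ multiplies $\phi$ by a cocycle in $Z(\hG)$, which defines $\omega$. Let $\hH$ be the identity component of its fixed group, and put $\cH=\hH\cdot\phi(W_F)$. This is an endoscopic datum for $(G,\theta,\omega)$ through which $\phi$ factors. Choose a $z$-pair, and twist $\xi_1$ so that $\phi_1$ is bounded. Since $\dim H_\ad<\dim G_\ad$, the parameter $\phi_1$ is rigid. This contradicts Lemma \ref{formal}(b).

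Thus $\Gamma\ne1$ and $Z(\Gamma)=1$. A power of Frobenius is central in $\Gamma$, so $\Gamma$ is finite. From now on we also take $|\Gamma|$ minimal, and $G$ is any $z$-extension of $G_\ad$.

STEP 3: The group $\Gamma$ is solvable. Let $\Gamma'$ be any normal subgroup of prime index $\ell$, and let $E/F$ be the corresponding extension. Then $\phi_E$ is rigid. By Lemma \ref{Psi} we can write $\Psi\phi=a\phi$, where $a$ is a cocycle of $\Gal(E/F)=\langle\sigma\rangle$ with values in the centralizer $\tilde S$ of $\phi_E$ in $\hG$.

Let $S$ be the centralizer of $\Gamma'$ in $\hG_\ad$. By Step 2, $\sigma$ fixes no element of $S$ other than $1$. So $S$ is finite, by Lemma \ref{fixed}(a). The map $x\mapsto x^{-1}\sigma(x)$ is then injective, hence bijective, on the image of $\tilde S$ in $S$. After conjugating, we may assume that $a$ has values in $Z(\hG)^{W_E}$.

Let $D=Z(G)$. By Lemma \ref{formal}(a), the image of $a$ in $\widehat D$ is the coboundary of an element of $\widehat D^{W_E}$. This group is connected, so the element lifts to $Z(\hG)^{W_E}$. Hence we may assume that $a$ has values in $Z^{W_E}$.

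The class of $a$ in $H^1(W_F,Z(\hG))$ is nontrivial and is killed by $\ell$. It does not depend on $\Gamma'$, because an element conjugating one central twist of $\phi$ to another is central by Step 2. So only one prime $\ell$ occurs, and $\Gamma^{\rm ab}$ is an $\ell$-group. Moreover $Z^{W_E}$ contains an element $z$ of order $\ell$.

STEP 4: Let $A$ be the smallest normal subgroup of $\Gamma$ such that $\Gamma/A$ is an $\ell$-group. It lies in $\Gamma'$, so it fixes $z$. Suppose that $\ell\nmid|A|$. Then $(\hG_\der^A)^0\neq1$ by Lemma \ref{fixed}(b). By Lemma \ref{fixed}(a), $\Gamma/A$ fixes a nontrivial element in the image of this group in $\hG_\ad$. This contradicts Step 2. Hence $\ell$ divides $|A|$.

Now $\Gamma/\Gamma_I$ is cyclic, hence an $\ell$-group. So $A$ lies in the preimage of the prime-to-$\ell$ part of $C$. It follows that $\ell$ divides $|P|$, that is, $\ell=p$ and $P\ne1$. Also $C\neq1$, since otherwise $\Gamma$ is a $p$-group and $A=1$.

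Let $d$ be a prime dividing $|C|$. As $d\nmid|\Gamma^{\rm ab}|$, Frobenius acts nontrivially on $C/C^d$. Thus $d\nmid q-1$, and $\phi$ is not good. This proves the first assertion. It also shows that $\Gamma\ne\Gamma_I$, so we can take $E/F$ unramified in Step 3. This gives (b), (c) and (d).
\end{proof}

\section{Parameters of type $E_6$ over close local fields}\label{Esix}

In this section $F$ is a local field of residue characteristic $3$, possibly of positive characteristic. We regard the simply connected group $E_6^\scn$ as a subgroup of $\GL_{27}(\C)$, with center $Z=\mu_3$. Let $V$ be a representation of $W_F$ with image in $\C^\times\cdot E_6^\scn$. Assume that its projective image $\Gamma\subset E_6^\ad$ satisfies Proposition \ref{minimal}(b). We call $E/F$ \emph{admissible} if it is a tower of totally ramified cyclic extensions.

\begin{proposition}\label{gamma}
Let $\chi$ be an unramified character of order $3$. There are an admissible extension $E/F$ and a character $\omega$ of $W_E$ such that
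\[\gamma(s,V_E\otimes\omega,\psi_E)\neq\gamma(s,V_E\otimes\omega\chi_E,\psi_E).\]
\end{proposition}

\subsection{The image}
We use two facts from the classification of elementary abelian $3$-subgroups (\cite{Gri91} and \cite[\S8]{AGMV}). Those in $E_6^\ad$ that do not lie in a torus have rank at most $4$. If $N\subset E_6^\scn$ is one of rank $3$ that does not lie in a torus, its centralizer is $Z\times N$.

\begin{lemma}\label{image}
There is a normal subgroup $N\cong(\Z/3)^3$ of $\Gamma$, central in $P$, whose preimage in $E_6^\scn$ acts on $V$ by $27$ distinct characters. The group $C$ has order $13$ and acts irreducibly on $N$. One of the following holds.
\begin{enumerate}[(i)]
\item $P=N$, and $V|_{I_F}$ has exactly one constituent of dimension one.
\item $\Delta=P/N\cong\Hom(N,Z)$ permutes the $27$ eigenlines simply transitively, $P$ is not elementary abelian, and $\Gamma/P\cong\Z/13\rtimes\Z/3$.
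\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be a minimal normal subgroup of $\Gamma$ inside $Z(P)$. If $C$ acted trivially on $N$, the $3$-group $\Gamma/\Gamma_I$ would fix an element of $N$ other than $1$, contrary to $Z(\Gamma)=1$. So the image of $C$ in $\Aut(N)$ contains an element $c$ of prime order $d$, and $N^c=1$. The group $\Gamma/\Gamma_I$ acts nontrivially on $C/C^d$, so $d\equiv1\pmod3$.

The Weyl group has order $2^7\cdot3^4\cdot5$, so it does not induce $c$. Hence $N$ does not lie in a torus, and it has rank at most $4$. Since $|\GL_4(\F_3)|=2^9\cdot3^6\cdot5\cdot13$, we get $d=13$, and $N$ has rank $3$. The commutator pairing $N\times N\to Z$ is alternating and $c$-invariant, so it is trivial. The action of $c$ splits the preimage of $N$ as $Z\times N$.

The $26$ nontrivial elements of $N$ are permuted transitively by $c$ and inversion. So they have the same trace $T$ on the Lie algebra. Elements of order $3$ in $E_6^\ad$ have centralizers of dimension $24$, $28$, $30$, $36$ or $46$, so $T\in\{-3,3,6,15,30\}$. Since $27$ divides $78+26T$, we have $T=-3$. These elements are thus of type $A_2^3$ and have trace $0$ on $V$. So $V|_N$ is the regular representation.

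Commutators embed the quotient by $N$ of the centralizer of $N$ in $E_6^\ad$ into $\Hom(N,Z)$. Hence $C$ acts faithfully on $N$ and has order $13$. Also $P/N$ is either trivial or all of $\Hom(N,Z)$.

In the first case $C$ fixes one eigenline and permutes the others freely, which gives (i). In the second case $P$ is the whole centralizer. Then $\Gamma/P$ is a nonabelian subgroup of $\GL_3(\F_3)$ of odd order that normalizes $C$, so it is $\Z/13\rtimes\Z/3$. Finally $P$ has order $3^6$ and does not lie in a torus, so it is not elementary abelian.
\end{proof}

In case (i), choose $\omega$ so that $V\otimes\omega$ contains the trivial character. Then $\gamma(s,V\otimes\omega,\psi)$ vanishes at $s=0$ and $\gamma(s,V\otimes\omega\chi,\psi)$ does not. This proves Proposition \ref{gamma} in that case.

We assume (ii) from now on. Then $P=[P,c]$ and $[\Gamma,\Gamma]=\Gamma_I$. So an admissible base change alters none of $\Gamma$, $\Gamma_I$, $P$ and $N$, and $V_E$ stays irreducible on wild inertia. Twisting by $\chi_E$ multiplies the $\gamma$-factor of $V_E\otimes\omega$ by $\chi(\varpi_F)^{\Sw(V_E\otimes\omega)}$, where $\Sw$ is the Swan conductor. It therefore suffices to prove the following.

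\begin{proposition}\label{swan}
In case {\rm(ii)}, there are an admissible $E/F$ and a character $\omega$ of $W_E$ with $3\nmid\Sw(V_E\otimes\omega)$.
\end{proposition}

\subsection{Passage to characteristic $3$}
Let $K_0\subset K$ be the fixed fields of $P$ and $N$, and let $L\subset K$ be the fixed field of the stabilizer of an eigenline. Then $K=LK_0$, and $V=\Ind_{W_L}^{W_F}\vartheta$ for a character $\vartheta$. A ratio of two $\Delta$-conjugates of $\vartheta_K$ is a character of $N$, and $N$ is central in $P$. Hence
\begin{equation}\label{second}
\vartheta_K^{(\sigma-1)(\tau-1)}=1\qquad(\sigma,\tau\in\Delta).
\end{equation}
The extension $K/K_0$ has a single ramification break $m$, since $C$ acts irreducibly on $\Delta$. Let $n$ be the largest upper break of $P$, viewed as a Galois group over $K_0$. Then $n>m$. Otherwise $P$ would be generated by $N$ and by the elementary abelian group $P^m$, so it would be elementary abelian.

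Suppose that $F$ has characteristic $0$. By Remark \ref{tower}, after an admissible base change $V$ is trivial on $I_F^{l}$, where $l=e(F/\Q_3)$. Deligne's isomorphism transfers $V$ to $\F_q((t))$. Every wild extension used below has its breaks smaller than the slope of $V$ at that stage, so it is fixed by $I_F^l$. A character $\omega$ as in Proposition \ref{swan} has slope at most that of $V_E$, since otherwise $27$ divides $\Sw(V_E\otimes\omega)$. So $E$ and $\omega$ transfer back, with the same conductors.

We may thus assume that $F=\F_q((t))$ and $K_0=\F_{q^3}((u))$, with $u^{13}=t$. Let $c$ generate the inertia subgroup of $\Gal(K/L)\cong\Gal(K_0/F)$. Put $\wp(x)=x^{27}-x$.

\begin{lemma}\label{normal}
After an admissible base change, $n>40m$ and $K=K_0(y)$, where $\wp(y)=f\in K_0$ has a pole of order $m$, with $3\nmid m$. Moreover $c(y)=\kappa y$ for some $\kappa\in\F_{27}^\times$ of order $13$.
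\end{lemma}
\begin{proof}
Identify $\Delta$ with $\F_{27}$ so that $c$ acts by a scalar. By Artin--Schreier theory, $K=K_0(y)$ with $\wp(y)=f$, and the class of $f$ modulo $\wp(K_0)$ is an eigenvector of $c$. By averaging, we may assume that $f$ is itself an eigenvector. Its exponents then lie in one nonzero class modulo $13$.

Modulo $\wp(K_0)$ we can write $f=f_0+f_1^3+f_2^9$, where the $f_j$ are polynomials in $u^{-1}$ with exponents prime to $3$. The nonzero $f_j$ have distinct degrees modulo $13$, and the largest degree is $m$. Replacing $y$ by $y^3$ or $y^9$, we may assume that $\deg f_0=m$.

Adjoining $\sqrt t$ doubles $n$ and all these degrees. After doing this several times, we find an integer $b>0$, divisible by $13$ and not by $3$, such that
\[\deg f_1,\ \deg f_2<b<m,\qquad n-b>40(m-b).\]
Let $Q=3^k$, where $k$ is a large power of $3$. Then $X^Q-X$ is the $k$-th iterate of $X^3-X$. So the equation $x^Q-x=u^{-b}$ defines an admissible extension $E/F$, each step of which has break $b$ over $K_0$. The new values of $m$ and $n$ are
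\[m'=b+Q(m-b),\qquad n'=b+Q(n-b),\]
and $n'>40m'$ for large $Q$.

There is a uniformizer $w$ of $K_0E$ with $x=w^{-b}$ and $u=w^Q(1-w^{b(Q-1)})^{-1/b}$. For $3\nmid i$, the difference $u^{-i}-w^{-iQ}$ has a pole of order $b+Q(i-b)$ in $w$. In particular it has no pole if $i<b$ and $Q$ is large. Since $Q$ is a power of $27$, the terms of $f$ in $w^{-3^jiQ}$ are congruent modulo $\wp(K_0E)$ to terms with poles of order at most $9m$. So the class of $f$ has a representative with a pole of order exactly $m'$, and $3\nmid m'$.

Projecting this representative to the eigenspace of $c$ changes it by an element of $\wp(K_0E)$ with a pole of order at most $m'$. That order is divisible by $27$, so it is smaller than $m'$. Finally $c(y)-\kappa y\in\F_{27}$, and a translation of $y$ makes this zero.
\end{proof}

\subsection{Proof of Proposition \ref{swan}}
We work in the situation of Lemma \ref{normal}. Let $v$ be the valuation with $v(u)=1$, so that $v(y)=-m/27$. Let $\psi$ be a character of $F$ that is trivial on the maximal ideal but not on the ring of integers. For $M/F$ finite and separable, with different $\mathfrak D_{M/F}$, put
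\[\psi_M=\psi\circ\Tr_{M/F},\qquad\delta(M)=v(\mathfrak D_{M/F})+v(\varpi_M)-v(\varpi_F).\]
Then $\psi_M$ is trivial on $\{v>-\delta(M)\}$ but not on $\{v\ge-\delta(M)\}$. We have $\delta(K_0)=0$ and $\delta(K)=\delta(L)=26m/27$.

The \emph{depth} of a character $\rho$ of $M^\times$ is the largest $v(x)$ with $\rho(1+x)\ne1$. If $M/M_0$ is totally ramified and $\rho$ has depth $d>0$, then
\begin{equation}\label{indswan}
v(\varpi_M)\,\Sw(\Ind_{W_M}^{W_{M_0}}\rho)=d+\delta(M)-\delta(M_0).
\end{equation}

STEP 1: Twist $V$ so that its Swan conductor is minimal. Put $\lambda=\Sw(V_{K_0})/27$. Then $\lambda\ge n>40m$.

Say that $\beta\in M$ \emph{represents} a character $\rho$ of $M^\times$ if $v(\beta)\ge-\lambda$ and
\[\rho(1+x)=\psi_M(\beta x)\quad\text{whenever }v(x)>\lambda/2.\]
Every $\beta$ with $v(\beta)\geq-\lambda$ represents some character. For such $x$, the norm of $1+x$ is $1+\Tr x$ up to an element of valuation greater than $\lambda$. So $\beta$ also represents $\rho\circ N_{M'/M}$ for every finite separable $M'/M$. If $-v(\beta)-\delta(M)>\lambda/2$, this number is the depth of $\rho$. By \eqref{indswan}, $\vartheta$ is represented by some $\beta\in L$ with $v(\beta)=-\lambda$.

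We also recall that fractional ideals in a tame Galois extension are cohomologically trivial. Hence an element that is Galois invariant modulo a fractional ideal is congruent, modulo that ideal, to an element of the base field. We refer to this as \emph{tame descent}.

STEP 2: Write $\beta=\sum_{i=0}^{26}\beta_iy^i$ with $\beta_i\in K_0$. The nonzero terms have distinct valuations. By \eqref{second},
\[v\big((\sigma-1)(\tau-1)\beta\big)\ge-\lambda/2-m\qquad(\sigma,\tau\in\Delta).\]
The group $\Delta=\F_{27}$ acts on $y$ by translation. So the coefficients of these second differences in the basis $y^i$ are $\F_{27}$-linear forms in the $\beta_i$, and they satisfy the same bound. A polynomial of degree less than $27$ is killed by all second differences exactly when it is a combination of $1,y,y^3,y^9$. Hence each $\beta_i$ with $i\notin\{0,1,3,9\}$ is an $\F_{27}$-linear combination of these forms. This gives
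\begin{equation}\label{beta}
\beta=\beta_0+\alpha_0y+\alpha_1y^3+\alpha_2y^9+\varepsilon,\qquad v(\varepsilon)\ge-\lambda/2-2m,
\end{equation}
where $\alpha_j=\beta_{3^j}$.

Suppose that $v(\beta-\beta_0)>-\lambda$. By tame descent there is $\beta_F\in F$ with $v(\beta-\beta_F)>-\lambda$. Twisting $V$ by a character represented by $-\beta_F$ then lowers its conductor, which is impossible. So one of the terms $\alpha_jy^{3^j}$ has valuation $-\lambda$.

Since $c(\alpha_j)=\kappa^{-3^j}\alpha_j$, the nonzero $\alpha_j$ have distinct valuations. Let $\alpha=\alpha_{j_0}$ have the smallest. Then
\[-\lambda+m/27\le v(\alpha)<-\lambda+m.\]

STEP 3: Choose $k\equiv-j_0\pmod 3$ with $Q=3^k>m$. Let $E=F(x)$, where the $k$-th iterate of $X^3-X$ sends $x$ to $t^{-m}=u^{-13m}$. This extension is admissible. Its steps have break $13m<n$ over $K_0$, and $\delta(K_0E)=13m(1-1/Q)$.

There is a uniformizer $w$ of $K_0E$ with $x=w^{-13m}$ and $v(u/w^Q-1)\ge26m/3>m$. Hence $f\equiv g^Q$ modulo the maximal ideal, where $g\in K_0E$ has a pole of order $m$ in $w$. Let $\wp(y_1)=g$. Then $y-y_1^Q\in K_0E$, so
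\[KE=K_0E(y_1),\qquad v(y_1)=-\frac m{27Q},\qquad\delta(KE)<14m.\]
Modulo $K_0E$ we have $y^{3^j}\equiv y_1^{3^{j'}}$, where $j'\in\{0,1,2\}$ is congruent to $j+k$ modulo $3$. In particular $y^{3^{j_0}}\equiv y_1$.

Substituting in \eqref{beta} gives $\beta=\beta'+\beta''$ with $\beta'\in K_0E$. Here $\beta''$ is the sum of $\alpha y_1$, of two terms in $y_1^3$ and $y_1^9$, and of $\varepsilon$. The coefficients of those two terms have valuation at least $v(\alpha)+1$, and $Q>m$. So $\alpha y_1$ dominates:
\begin{equation}\label{betapp}
v(\beta'')=v(\alpha)-\frac m{27Q}\in[-\lambda,-\lambda+m).
\end{equation}
This number is not in the value group of $K_0E$. Since $\beta\in L$, tame descent lets us take $\beta'\in E$ without changing \eqref{betapp}.

Let $\omega$ be a character of $E^\times$ represented by $-\beta'$. Then $\beta''$ represents $\vartheta_{KE}\,\omega_{KE}$. As $\lambda-15m>\lambda/2$, this character has depth $-v(\beta'')-\delta(KE)$. Applying \eqref{indswan} to $KE/K_0E$, we get
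\[13\,\Sw(V_E\otimes\omega)=\Sw\big((V_E\otimes\omega)_{K_0E}\big)=-27Q\big(v(\beta'')+\delta(K_0E)\big)\equiv m\pmod{27}.\]
Since $3\nmid m$, this proves Proposition \ref{swan}, and with it Proposition \ref{gamma}.\qed

\section{A symmetry in residue characteristic $2$}\label{two}

In this section $p=2$. We construct an involution $\Psi$ of all the sets $\Phi(G)$. The construction makes no reference to a correspondence.

\subsection{The construction}
Let $\eta:W_{\Q_2}\to\Z/2$ be the nontrivial unramified character, and let $\eta_F$ be its restriction to $W_F$. Let $J_F$ be the closed subgroup generated by the Sylow pro-$17$ subgroups of $I_F$. It is normal in $W_F$.

\begin{definition}
An irreducible representation of $J_F$ is \emph{special} if it has dimension $17$ and its projective image is isomorphic to $\F_{256}\rtimes\mu_{17}$. For a representation $V$ of $J_F$, or of a group containing it, let $\spc(V)\in\Z/2$ be the number of special constituents of $V|_{J_F}$, counted with multiplicity.
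\end{definition}

The function $\spc$ is additive and vanishes if $\dim V\le16$. It is unchanged by twisting, by duality and by conjugation.

Let $E/F$ be cyclic with $\eta_E\ne0$. Then $F$ has odd residue degree. Since $2$ has order $8$ modulo $17$, we have $\mu_{17}\not\subset F$. So $17\nmid e(E/F)$ and $J_E=J_F$. Hence, for every cyclic $E/F$,
\begin{equation}\label{spres}
\spc(V_E)\,\eta_E=\spc(V)\,\eta_E.
\end{equation}

Call a simple factor of $\hG_\scn$ \emph{large} if it is $\Spin_N$ with $N\ge17$. Let $X(\hG)$ be the $\F_2$-vector space with the large factors as a basis. Let $\epsilon_i$ generate the kernel of $\Spin_N\to\SO_N$ in the factor $i$. Then $i\mapsto\epsilon_i$ defines a $W_F$-map $X(\hG)\to Z(\hG_\scn)\to Z(\hG)$.

Let $W_{F_i}$ be the stabilizer of the factor $i$. A parameter $\phi$ gives a homomorphism from $L_{F_i}$ to $\Aut(\Spin_N)=\GO_N/\C^\times$. Lift it to a representation $V_i$ with values in $\GO_N$; this is unique up to twist. By Shapiro's lemma, there is a unique class $a(\phi)\in H^1(W_F,X(\hG))$ whose $i$-th coordinate on $W_{F_i}$ is $\spc(V_i)\,\eta_{F_i}$ for all $i$. Define
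\[\Psi\phi=a(\phi)\,\phi.\]
The class $a(\phi)$ depends only on $\bar\phi|_{I_F}$, so $\Psi$ is an involution.

\begin{lemma}\label{nontrivial}
$\Psi$ is not the identity for $G=\GSp_{16}$ over $\Q_2$.
\end{lemma}
\begin{proof}
Let $L=\Q_2(2^{1/17})$ and let $\rho$ be a quadratic character of $L^\times$ of Swan conductor $1$. The field $L(\mu_{17})$ has residue field $\F_{256}$. Over it, $\rho$ gives a nontrivial character of $U^1/U^2\cong\F_{256}$. The $17$ conjugates of this character are distinct, and they generate the dual of $\F_{256}$.

So $\Ind_{W_L}^{W_{\Q_2}}\rho$ is orthogonal, and its restriction to $J_{\Q_2}$ is special. Twist it into $\SO_{17}$ and lift it to a bounded parameter $\phi$ in $\GSpin_{17}$. Then $\Psi\phi=\epsilon^\eta\phi$. An element conjugating $\phi$ to $\Psi\phi$ would centralize an irreducible subgroup of $\SO_{17}$. It would therefore be central, which is impossible.
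\end{proof}

\subsection{Twisted endoscopy}
\begin{lemma}\label{endo}
In the setting of {\rm(L4)}, put $a=a(\phi_1)\in H^1(W_F,X(\hH))$. Then $\Psi\phi_1=\xi_1(a\varphi)$ and $\Psi\phi=\xi(a\varphi)$. Also, $\Psi$ commutes with the embeddings of Levi subgroups.
\end{lemma}
\begin{proof}
The first equality holds by definition. For the second, each simple factor of $\hH$ embeds diagonally in one $\hat\theta$-orbit of simple factors of $\hG$. It is a factor of the fixed group of a semisimple automorphism of any one of them. Inspection of these fixed groups shows that a large factor of $\hH$ arises only from an orbit of type $A$ or from an orbit of large factors.

In the first case the factor maps to a special linear group through $\SO_N$, so its element $\epsilon$ maps to $1$. In the second case $\epsilon$ maps to the product of the $\epsilon_i$ over the orbit. We obtain a $W_F$-map $X(\hH)\to X(\hG)$ that is compatible with $\xi$. We show that it sends $a$ to $a(\phi)$, one coordinate at a time.

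Fix a large factor $i$ of $\hG$. Let $\mathcal O$ be its $\hat\theta$-orbit and $W_{F_{\mathcal O}}$ the stabilizer of $\mathcal O$. The extension $F_i/F_{\mathcal O}$ is cyclic, because $W_F$ commutes with $\hat\theta$. The automorphism $(\Ad(s)\hat\theta)^{|\mathcal O|}$ acts on the factor $i$ through a semisimple element $s_i\in\mathrm O(V_i)$. The group $L_{F_i}$ commutes with $s_i$ up to a sign character $\nu$. Let $V_i(z)$ denote the eigenspaces of $s_i$. The large factors of $\hH$ over $\mathcal O$ are those of $\Spin(V_i(1))$ and $\Spin(V_i(-1))$ whose spaces have dimension at least $17$.

Suppose that $\nu=1$. The spaces $V_i(z)$ and $V_i(z^{-1})$ are dual up to twist, so
\[\spc(V_i)=\spc(V_i(1))+\spc(V_i(-1)).\]
A space of dimension at most $16$ contributes $0$. The stabilizer of a large factor of $\hH$ over $\mathcal O$ lies between $W_{F_i}$ and $W_{F_{\mathcal O}}$. So by \eqref{spres}, the $i$-th coordinate of the image of $a$ is $\spc(V_i)\eta_{F_i}$.

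Suppose that $\nu\neq1$, and let $F_i'/F_i$ be the corresponding quadratic extension. Then $J_{F_i}$ preserves each $V_i(z)$, while $W_{F_i}$ exchanges $V_i(z)$ and $V_i(-z)$. So $\spc(V_i)=0$. The two possible large factors of $\hH$ are also exchanged. Hence the $i$-th coordinate of the image of $a$ is the corestriction from $F_i'$ to $F_i$ of a multiple of $\eta_{F_i'}$. This is a multiple of $2\eta_{F_i}=0$.

Levi subgroups are the case where $\theta=1$ and $s$ is a general element of $(Z(\widehat M)^{W_F})^0$.
\end{proof}

\subsection{Representations of the $L$-group}
\begin{lemma}\label{traces}
Let $S_\phi$ be the centralizer of $\phi$ in $\hG$, which is also that of $\Psi\phi$. For every representation $r$ of ${}^LG$, the representations of $S_\phi\times L_F$ given by $r\circ\phi$ and $r\circ\Psi\phi$ have the same character.
\end{lemma}
\begin{proof}
Fix a cocycle $a$ in the class $a(\phi)$. Let $x=s\,\phi(w,h)$ be semisimple, with $s\in S_\phi$. It suffices to prove that $a(w)x$ is $\hG$-conjugate to $x$.

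STEP 1: Conjugation by central elements changes $a(w)$ by an arbitrary element of $(1-w)X(\hG)$. So only the sum of its coordinates over each $w$-orbit matters. For an orbit of length $k$ through $i$, this sum is the $i$-th coordinate of $a(w^k)$, namely $\spc(V_i)\eta(w^k)$. Assume that it equals $1$.

The element $x^k$ acts on the factor $i$ through a semisimple $x_i\in\mathrm O(V_i)$. We claim that both $1$ and $-1$ are eigenvalues of $x_i$. Granting this, let $g\in\Spin(V_i)$ be the product of two unit eigenvectors with these eigenvalues. Then $x^kgx^{-k}=\epsilon_ig$. So $g'=\prod_{j=0}^{k-1}x^jgx^{-j}$ satisfies $g'^{-1}xg'=\epsilon_ix$. Doing this for each such orbit proves the lemma.

STEP 2: We reduce the claim to dimension $17$. The element $s$ commutes with $J=J_{F_i}$ on $V_i$, since $J$ has no quadratic characters. So $x_i$ normalizes the image of $J$ and acts on it as $w^k$ does.

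Consider the special isotypic components of $V_i|_J$ that are nondegenerate and have odd multiplicity. Their number is odd, because the degenerate components occur in dual pairs. Hence $x_i$ has an orbit of odd length $d$ on them. Let $U\otimes M$ be a component in this orbit, with $U$ special. If $x_i^d$ has characteristic polynomial $R(T)$ on $U\otimes M$, then $x_i$ has characteristic polynomial $R(T^d)$ on the sum over the orbit. So it suffices to treat $x_i^d$ on $U\otimes M$.

There we can write $x_i^d=y\otimes y'$, with $y\in\SO(U)$ and $y'\in\mathrm O(M)$. Both dimensions are odd. So $y'$ has an eigenvalue $\pm1$, and $y$ has the eigenvalue $1$. It remains to show that $y$ has the eigenvalue $-1$.

STEP 3: The projective image of $J$ is a subgroup $B\rtimes\langle\tau\rangle$ of $\SO(U)$, with $B\cong\F_{256}$ and $\tau$ of order $17$. The element $y$ normalizes it. Since $\eta(w^{kd})=1$, it acts on the quotient $\Z/17$ by an odd power of $2$. This is an automorphism of order $8$.

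Choose an orthonormal basis of $B$-eigenvectors that is permuted by $\tau$. By Sylow's theorem $y=by_0$, where $b\in B$ and $y_0$ normalizes $\langle\tau\rangle$. The signed permutation matrix $y_0$ preserves the line fixed by $\tau$, so it is $\pm1$ times a permutation matrix. The permutation has one fixed point and two $8$-cycles.

Let $\chi_0,\chi_1,\chi_2$ be the characters of $B$ given by the product of the diagonal entries over these three orbits. They are invariant under $y_0$, and $\chi_0\chi_1\chi_2=\det=1$, and $\chi_0\ne1$. Now $y_0$ acts on the dual of $B$, a line over $\F_{256}$, semilinearly with respect to an automorphism of order $8$. So it fixes at most one nontrivial character. Hence $\chi_j=1$ for $j=1$ or $j=2$. On that cycle $y$ has characteristic polynomial $T^8-\chi_j(b)=T^8-1$, which vanishes at $-1$.
\end{proof}

\section{Characterizations of the local Langlands correspondence}\label{final}

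\subsection{The local conditions}
\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\cL$ and $\cL'$ satisfy (L1)--(L6), and let $\Psi$ be as in Lemma \ref{Psi}. Any $\phi$ becomes good over some unramified extension $E$. By Proposition \ref{minimal}, $(\Psi\phi)_E=\Psi(\phi_E)=\phi_E$. So $\cL$ and $\cL'$ agree on $I_F\times\SL_2(\C)$, for every $p$.

Let $p$ be odd, and suppose that some parameter is not rigid. Take $\phi$ as in Proposition \ref{minimal}. Since $p$ divides $|Z|$, the group has type $A$, or it has type $E_6$ and $p=3$. The Galois action on the Dynkin diagram is through a quotient of $\Gamma$ of order at most $2$. As $\Gamma^{\rm ab}$ is a $p$-group, the group is split. In type $A$ we may take $G=\GL_n$, and this contradicts (L6).

In type $E_6$, take $G$ to be the Levi subgroup of that type in $(E_7^\scn\times\mathbb G_m)/\mu_2$. Its center is a split torus and its derived group is simply connected, so it is a $z$-extension of $E_6^\ad$. The Langlands--Shahidi representation $r$ of $\hG$ has dimension $27$. The center $Z(\hG)$ acts on it through a character with connected kernel. So every twist of $V=r\circ\phi$ comes from a central twist of $\phi$.

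We have $r\circ\Psi\phi=V\otimes\chi$, with $\chi$ unramified of order $3$. Let $E/F$ be admissible and let $\omega$ be a unitary character of $W_E$. By Lemmas \ref{Psi} and \ref{formal}(a), there is one packet of $G(E)$ to which the two correspondences attach $V_E\otimes\omega$ and $V_E\otimes\omega\chi_E$. By (L6) these representations have the same $\gamma$-factor. The same follows for all $\omega$ by shifting $s$. This contradicts Proposition \ref{gamma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Put $\cL'=\Psi\circ\cL$, with $\Psi$ the involution of Section \ref{two}. By construction, $\Psi$ is trivial for tori and for $\GL_n$. It commutes with products, with restriction of scalars and with the maps ${}^Lf$. So $\cL'$ is a correspondence, and it satisfies (L1) and (L2).

It has the same packets as $\cL$, so it satisfies (L3). Lemma \ref{endo} gives (L4). The same lemma gives (L5), because $a(\phi)$ depends only on the restriction of $\phi$ to inertia. Lemma \ref{traces} gives $r\circ\cL'(\pi)\cong r\circ\cL(\pi)$, and hence (L6). Finally $\cL'\ne\cL$ by Lemma \ref{nontrivial}.
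\end{proof}

\subsection{The characterization by close local fields}
\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\cL$ and $\cL'$ satisfy (L3), the cyclic base change identities and (DK). Let $\Psi$ be as in Lemma \ref{Psi}, and fix $\phi\in\Phi(G)$.

Using a finite Galois form of the $L$-group, let $\Lambda$ be the Zariski closure of the image of $(\phi,\Psi\phi)$. Its group of components is $\Gal(M/F)$ for a finite Galois extension $M$. If $E/F$ is finite and $W_E$ surjects onto $\Gal(M/F)$, then $L_E$ has dense image in $\Lambda$. For such $E$, any element that conjugates $\phi_E$ to $(\Psi\phi)_E$ also conjugates $\phi$ to $\Psi\phi$.

Let $F_1/F$ be unramified, of large degree prime to $[M:F]$. The continuous homomorphisms $F_1^\times\to\Z_p$ have $p^{[F_1:\Q_p]+1}$ distinct reductions modulo $p$. So one of these reductions is ramified and does not factor through $\Gal(MF_1/F_1)$. The corresponding $\Z_p$-extension of $F_1$ is totally ramified and is linearly disjoint from $MF_1$. Each of its layers $E$ is a tower of cyclic extensions over $F$, and $W_E$ surjects onto $\Gal(M/F)$.

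By Remark \ref{tower}, we can choose $E$ so that (DK) applies both to $\phi_E$ for $\cL'$ and to $(\Psi\phi)_E$ for $\cL$. By Lemma \ref{Psi}, we have $\Pi'_{\phi_E}=\Pi_{(\Psi\phi)_E}$. Take a member of this packet. The Genestier--Lafforgue parameter of its Kazhdan transfer is the Deligne transfer of both $\phi_E^\sss$ and $(\Psi\phi)_E^\sss$. Hence $\phi_E=(\Psi\phi)_E$, and therefore $\phi=\Psi\phi$.
\end{proof}

\begin{remark}
In parts (1) and (2), uniqueness passes to the rest of the conjectural correspondence in the usual way. The Langlands classification extends $\cL$ to all irreducible representations. Once the stable characters are known, the normalized endoscopic identities and linear independence of characters determine the packets on inner forms, together with the labels of their members; compare \cite{BMY}.
\end{remark}

\end{document}
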